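\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\IP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\DD}{\mathbb D}
\newcommand{\BB}{\mathcal B}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\XX}{\mathcal X}
\newcommand{\PPP}{\mathfrak P}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bw}{\boldsymbol\omega}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\bt}{\boldsymbol\tau}
\newcommand{\bn}{\boldsymbol n}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
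\newtheorem*{mt}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Exponential mixing for the Navier--Stokes system\\ with a one-dimensional boundary noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the 2D Navier--Stokes system in a bounded domain when the boundary velocity on the $k$-th unit interval of time is $\xi_k\varphi$. Here $\varphi$ is a fixed profile supported in an arbitrarily small space-time region, and $\xi_k$ are bounded i.i.d.\ real random variables. We prove that, for a generic smooth~$\varphi$, the flow is exponentially mixing in the dual-Lipschitz metric for every viscosity. Earlier results required a number of random modes that depends on the viscosity. The profile may be taken tangent to the boundary. The proof combines an abstract transversality theorem with an asymptotic formula for the interaction of two short boundary waves.
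\end{abstract}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Shirikyan showed in~\cite{Shi21} that local stabilisability and approximate controllability to a point make a random dynamical system exponentially mixing, and he verified both properties for planar flows with a random boundary velocity. In his theorem, the noise must contain at least $N_\nu$ independent modes on each unit interval of time, where $N_\nu$ depends on the viscosity and on the size of the noise. This is inherent in the method, which damps all unstable directions in a single time step. We prove that one mode in general position is enough, and that the same mode serves for all viscosities and all amplitudes.

Let $D\subset\R^2$ be a bounded connected domain with smooth boundary. The problem under study is
\begin{gather}
\p_tu+\langle u,\nabla\rangle u-\nu\Delta u+\nabla q=0,\quad \diver u=0\quad\text{in }D,\label{NS}\\
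u(t)\bigr|_{\p D}=\eta_k(t-k+1)\quad\text{for }k-1\le t<k,\quad k\ge1.\label{BC}
\end{gather}
Put $J=[0,1]$ and $\Sigma=J\times\p D$, and fix a non-empty open set $\Sigma_0$ whose closure lies in $(0,1)\times\p D$. Let $\EE$ be the Fr\'echet space of $C^\infty$ vector fields on~$\Sigma$ that are supported in~$\overline\Sigma_0$ and have, at each time, zero flux through each component of~$\p D$. Let $\EE_\tau\subset\EE$ be the subspace of fields tangent to~$\p D$. We take
\[
\eta_k(t,x)=\xi_k\,\varphi(t,x),
\]
where the \emph{profile} $\varphi\in\EE$ is deterministic and $\xi_k$ are i.i.d.\ real random variables subject to the following condition.

\smallskip
\noindent{\bf(H)} {\sl The law of $\xi_k$ has a density of bounded variation whose support is compact and contains zero.}

\smallskip
\noindent For example, $\xi_k$ may be uniform on $[0,b]$ for any $b>0$. The complete form of our result is Theorem~\ref{t:main}; its principal case reads as follows.

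\begin{mt}
There is a dense $G_\delta$ set of profiles $\varphi\in\EE$ with the following property. For every $\nu>0$ and every law satisfying~{\rm(H)}, there are a probability measure $\boldsymbol\mu$ on $C(J,L^2)$ and numbers $C,\gamma>0$ such that each solution of \eqref{NS}, \eqref{BC} with a deterministic initial state satisfies
\[
\|\mathcal D(\boldsymbol u_k)-\boldsymbol\mu\|_L^*\le C\bigl(1+\|u(0)\|_{L^2}\bigr)e^{-\gamma k},\quad k\ge1,
\]
where $\boldsymbol u_k(t)=u(k-1+t)$ for $t\in J$. The same is true with $\EE_\tau$ in place of~$\EE$.
\end{mt}

The dimension of the noise obviously cannot be lowered further. Theorem~\ref{t:main} also allows an additional smooth noise with no product structure, and it shows that, without any condition on the position of the supports, the number of ergodic stationary measures is finite. The tangential case, in which the wall slides along itself and no fluid crosses it, is not covered by~\cite{Shi21} for any number of modes. The obstacle to purely tangential localised control is a lack of unique continuation; see the discussion in~\cite{LPT20}.

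Mixing is well understood when the noise acts on all determining modes; see~\cite{FM95,KS00,EMS01,BKL02} and the book~\cite{KS12}. On the torus, Hairer and Mattingly~\cite{HM06,HM08} (white noise) and Kuksin, Nersesyan, and Shirikyan~\cite{KNS20} (bounded noise) reduced the number of spatial modes to one that does not depend on~$\nu$. Their noises act in the whole domain and contain infinitely many independent variables per unit time. For noises localised in physical space, the results on the Navier--Stokes system are~\cite{Shi15,Shi21} and the recent theorem of Liu, Xiang, and Zhang~\cite{LXZ26} on a force generated by a stochastic heat equation. All three require sufficiently many modes for the given data. Extensions of the controllability method to correlated noises are given in~\cite{KS25,GK26}. For kicks of a fixed finite dimension, absolute continuity of finite-dimensional projections was proved in~\cite{AKSS07}. A related question of Agrachev~\cite{Agr13}, which we do not address, asks for approximate controllability by a localised finite-dimensional space of forces independent of~$\nu$; see~\cite{NR22}. Apart from contracting regimes, we know of no earlier mixing theorem for the Navier--Stokes system in which the number of random variables per unit time is finite and independent of the viscosity.

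The proof has three parts. First, mixing holds if the linearised system can be stabilised, over many time steps and with high probability, by varying the numbers~$\xi_k$. This part follows known lines: the change of variables in the noise is that of~\cite{Shi15,Shi21}, the regularised inverse comes from~\cite{HM06,KNS20}, and the conclusion is drawn as in~\cite{IM50,HM08}. Second, a failure of stabilisation produces an adjoint solution that satisfies one scalar constraint at each step but has, in effect, a bounded number of degrees of freedom. We show that most perturbations of the profile exclude such solutions. This count is in the spirit of delay embedding theorems~\cite{Tak81,SBDH03} and of the transversality arguments in~\cite{ST80,Tsu05}. The difficulty here is that a perturbation of~$\varphi$ changes the chaotic trajectory as well as the constraints. We overcome it with perturbations whose effect is small but has a large derivative in~$\xi$. Third, such perturbations exist. A short wave in the perturbation resonates with a short wave in the profile and produces a mean slip velocity with an extra factor of~$\xi$. This is the classical steady streaming~\cite{Ril01}, and we iterate it in the manner of the Agrachev--Sarychev saturation~\cite{AS05}.

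We do not exhibit an explicit profile, and we do not decide whether the conclusion holds for \emph{every} profile. We expect that it does not, because a symmetric profile leaves the symmetric flows invariant. The analogous conjecture on the torus~\cite[Remark~2.4]{HM06} has been confirmed, for a particular forcing, at the level of Galerkin truncations~\cite{HS26}. Since~\cite{Shi21} allows an arbitrary basis of modes, our theorem does not formally contain its result.

Section~\ref{s1} contains the two abstract theorems. Section~\ref{s2} deals with the Navier--Stokes system and the interaction of boundary waves. The main result is stated and proved in Section~\ref{s3}, and three auxiliary results are collected in the appendix.

\subsubsection*{Notation}
We write $\mathcal D(\xi)$ for the law of~$\xi$ and $\PP(X)$ for the set of probability measures on a metric space~$X$. The dual-Lipschitz distance $\|\mu-\mu'\|_L^*$ is the supremum of $|(f,\mu)-(f,\mu')|$ over all~$f$ for which the sum of the supremum norm and the Lipschitz constant is at most~$1$. We put $\osc f=\sup f-\inf f$ and denote by $|f|_\alpha$ the H\"older seminorm of exponent~$\alpha$. The norm and the scalar product of the basic Hilbert space are $\|\cdot\|$ and $(\cdot,\cdot)$. The singular values of a bounded operator~$A$, defined by the minimax principle, are $s_1(A)\ge s_2(A)\ge\cdots$.

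\section{Mixing for a generic one-dimensional noise}\label{s1}

\subsection{Description of the model}\label{s1.1}
Let $H$ be a separable Hilbert space, $V$ a Hilbert space compactly embedded in~$H$, and $G$ a Banach space. We consider the system
\begin{equation}\label{rds}
u_k=S_\nu(u_{k-1},\xi_k\varphi+\zeta_k),\quad k\ge1,
\end{equation}
where $\nu>0$ and $\varphi\in G$. All the variables $\xi_k,\zeta_k$ are independent, the $\xi_k$ are real with a density~$p$, and the $\zeta_k$ have a law~$\ell$ with compact support $\KK\subset G$. The law~$\ell$ is fixed once and for all, and the case $\zeta_k=0$ is included. The map~$S$ has two properties.

\medskip
\underline{\it Regularity}. The map $S:(0,\infty)\times H\times G\to V$ is infinitely differentiable. It is bounded, with each of its derivatives, when $\nu$, $\nu^{-1}$, $\|u\|$, and $\|\eta\|_G$ are bounded.

\medskip
\underline{\it Dissipativity}. For any $\rho\ge1$ there are $a<1$ and $C>0$ such that
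\begin{equation}\label{diss}
\|S_\nu(u,\eta)\|\le a\|u\|+C\|\eta\|_G\quad\text{for }u\in H,\ \|\eta\|_G\le\rho,\ \rho^{-1}\le\nu\le\rho.
\end{equation}

In the rest of this section we fix an integer $R\ge1$ and assume that
\[
\nu\in[R^{-1},R],\qquad\varphi\in\OO:=\{\|\varphi\|_G<R\},\qquad p\in\PP_R,
\]
where $\PP_R$ is the set of densities of bounded variation that do not exceed~$R$ and vanish outside $[-R,R]$. Put $\Omega=[-R,R]\times\KK$ and write $\omega=(\xi,\zeta)$ for its points. The law $\IP_p$ of $(\omega_1,\dots,\omega_n)$ satisfies $\IP_p\le R^n\mathfrak m^n$, where $\mathfrak m$ is the product of the Lebesgue measure and~$\ell$.

By the two hypotheses, for suitable $R_1$ and~$R_2$ the set
\[
X=\{u\in V:\|u\|\le R_1,\ \|u\|_V\le R_2\}
\]
is invariant under \eqref{rds} for all $\nu$, $\varphi$, $\omega_k$ as above, and every trajectory enters it after at most $C\log(2+\|u_0\|)$ steps. It is convex, and it is compact in the metric of~$H$, with which we endow it. Let $Z=[R^{-1},R]\times X\times\Omega$. For $z=(\nu,u,\xi,\zeta)$, we set
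\begin{gather*}
T_\varphi(z)=S_\nu(u,\xi\varphi+\zeta),\qquad A_\varphi(z)=D_uT_\varphi(z),\qquad b_\varphi(z)=\p_\xi T_\varphi(z),\\
Y_\varphi(z)=(D_\eta S_\nu)(u,\xi\varphi+\zeta)\in\mathcal L(G,H).
\end{gather*}
Since $A_\varphi(z)$ is uniformly bounded from $H$ to~$V$, there are $C_0\ge1$ and positive numbers $\e_i\downarrow0$ such that
\begin{equation}\label{sing}
\|A_\varphi(z)\|\le e^{C_0},\quad s_i(A_\varphi(z))\le\e_i\quad\text{for }\varphi\in\OO,\ z\in Z.
\end{equation}
We now introduce two properties of a profile.

\medskip
\underline{\it Stabilising profiles}. Let $\BB_n(\varphi)$ be the set of words $\bw=(\omega_1,\dots,\omega_n)\in\Omega^n$ for which there are $\nu\in[R^{-1},R]$, $u_0,\dots,u_n\in X$, and $\psi_0,\dots,\psi_n\in H$ such that, with $z_j=(\nu,u_{j-1},\omega_j)$ and $1\le j\le n$,
\begin{equation}\label{bad}
\begin{gathered}
u_j=T_\varphi(z_j),\qquad\psi_{j-1}=A_\varphi(z_j)^*\psi_j,\qquad(\psi_j,b_\varphi(z_j))=0,\\
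\|\psi_n\|=1,\qquad\|\psi_0\|\ge e^{-n}.
\end{gathered}
\end{equation}
We call $\varphi\in\OO$ \emph{stabilising} if, for some $n\ge1$,
\begin{equation}\label{stab}
\sup_{p\in\PP_R}\IP_p(\BB_n(\varphi))<\beta:=(8C_0)^{-1}.
\end{equation}

\underline{\it Saturated profiles}. For an $H$-valued function $F(z)$ that is smooth in $(u,\xi)\in H\times\R$, put
\[
[F]=\sup_Z\bigl(\|F\|+\|D_uF\|\bigr),\qquad\|F\|_Z=[F]+\sup_Z\|\p_\xi F\|.
\]
Let $\TT\subset G$ be a vector subspace and let $c(\nu)$ be a positive continuous function. Given $\varphi\in\OO$, we say that $F$ is \emph{attainable} if it is a limit, for $\|\cdot\|_Z$, of functions $z\mapsto Y_\varphi(z)\chi$ with $\chi\in\TT$. We call $\varphi$ \emph{saturated} if the following conditions hold.
\begin{itemize}
\item[\bf(S1)] The function $c(\nu)\xi\,Y_\varphi(z)\chi$ is attainable for every $\chi\in\TT$.
\item[\bf(S2)] If $z\in Z$, $\xi\ne0$, and $\psi\in H$ is orthogonal to $Y_\varphi(z)\TT$, then $A_\varphi(z)^*\psi=0$.
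\end{itemize}

\begin{lemma}\label{l:open}
The set $\{(\varphi,\bw):\bw\in\BB_n(\varphi)\}$ is closed in $\OO\times\Omega^n$, and the set of stabilising profiles is open in~$G$.
\end{lemma}

\begin{proof}
Replacing $\|\psi_n\|=1$ by $\|\psi_n\|\le1$ in \eqref{bad} does not change $\BB_n(\varphi)$. The operators $A_\varphi(z)$ are compact and depend continuously on $(\varphi,z)$. Hence the modified relations pass to the limit when $\varphi$, $\bw$, $\nu$, $u_0$ converge and $\psi_n$ converges weakly. This proves the first claim. It follows that any open neighbourhood $O$ of $\BB_n(\varphi)$ contains $\BB_n(\varphi')$ for all $\varphi'$ close to~$\varphi$. Choosing $O$ so that $R^n\mathfrak m^n(O\setminus\BB_n(\varphi))$ is small, we see that \eqref{stab} persists.
\end{proof}

\subsection{Uniqueness and exponential mixing}
Let $\PPP_k$ and $\PPP_k^*$ be the Markov operators of~\eqref{rds}. All stationary measures are carried by~$X$, and at least one exists by compactness.

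\begin{theorem}\label{t:mix}
Let $\varphi$ be stabilising, $\nu\in[R^{-1},R]$, and $p\in\PP_R$. Then \eqref{rds} has finitely many ergodic stationary measures. If the supports of $p$ and~$\ell$ contain zero, then the stationary measure $\mu$ is unique, and there are $C,\gamma>0$ such that
\begin{equation}\label{mix}
\|\PPP_k^*\lambda-\mu\|_L^*\le Ce^{-\gamma k}\quad\text{for }k\ge0,\ \lambda\in\PP(X).
\end{equation}
\end{theorem}

\begin{proof}
{\it Step 1: Contraction on average}. Take $n$ as in~\eqref{stab}. Let $T^n(u,\bxi,\boldsymbol\zeta)$ be the state at time~$n$ of the trajectory issued from~$u$, and put $\bA=D_uT^n$ and $\bB=D_{\bxi}T^n:\R^n\to H$. In the notation of \eqref{bad}, we have $\psi_0=\bA^*\psi_n$, and the numbers $(\psi_j,b_\varphi(z_j))$ are the components of $\bB^*\psi_n$. For $r>0$, let
\[
a_r(\bw)=\max_{u\in X}\|r(r+\bB\bB^*)^{-1}\bA\|.
\]
As $r\downarrow0$, the norm on the right decreases to the norm of the restriction of $\bA^*$ to $\ker\bB^*$. It is continuous in~$u$ for $r>0$, and $X$ is compact, so the limit commutes with the maximum. Thus $a_r$ decreases to a function that is bounded by $e^{C_0n}$ everywhere and by $e^{-n}$ outside $\BB_n(\varphi)$. With $\alpha=(2C_0n)^{-1}$, we get
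\[
\lim_{r\to0}\E\,a_r^\alpha\le e^{-1/(2C_0)}+\beta e^{1/2}\le1-\frac1{4C_0}+\frac{e^{1/2}}{8C_0}<1.
\]
Fix $r>0$ for which $\E\,a_r^\alpha<1$.

\smallskip
{\it Step 2: A Doeblin--Fortet inequality}. For $u,u'\in X$ and fixed $\boldsymbol\zeta$, define
\[
\Phi(\bxi)=-\varsigma(\bxi)\,\bB^*(r+\bB\bB^*)^{-1}\bA(u'-u),
\]
where $\bA$ and $\bB$ are evaluated at $(u,\bxi,\boldsymbol\zeta)$, and $\varsigma\in C_0^\infty(\R^n)$ equals~$1$ on $[-R,R]^n$. Then $\|\Phi\|_{C^1}\le C\|u-u'\|$. On $[-R,R]^n$, we have $\bA(u'-u)+\bB\Phi=r(r+\bB\bB^*)^{-1}\bA(u'-u)$, so Taylor's formula gives
\[
\|T^n(u',\bxi+\Phi(\bxi),\boldsymbol\zeta)-T^n(u,\bxi,\boldsymbol\zeta)\|\le\bigl(a_r(\bw)+C\|u-u'\|\bigr)\|u-u'\|.
\]
Let $f\in C^\alpha(X)$, and extend it to $H$ with the same oscillation and seminorm. By Lemma~\ref{l:bv}, if $\|u-u'\|\le\delta_0$ with $\delta_0$ small, then
\[
|\PPP_nf(u)-\PPP_nf(u')|\le\bigl(\E\,a_r^\alpha+(C\delta_0)^\alpha\bigr)|f|_\alpha\|u-u'\|^\alpha+C\|u-u'\|\osc f.
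\]
For the other pairs, the left-hand side is at most $\osc f$. Hence $|\PPP_nf|_\alpha\le q|f|_\alpha+C\osc f$ with some $q<1$. Since $\PPP_n$ does not increase the oscillation, there is $C_1\ge1$ such that
\begin{equation}\label{DF}
|\PPP_{jn}f|_\alpha\le q^j|f|_\alpha+C_1\osc f,\quad j\ge0.
\end{equation}

{\it Step 3: Conclusion}. Let $\mathcal I$ be the space of $\PPP_n$-invariant functions in $C^\alpha(X)$. By \eqref{DF}, $|g|_\alpha\le C_1\osc g$ on~$\mathcal I$, so $\dim\mathcal I<\infty$ by the Arzel\`a--Ascoli theorem. For $f\in C^\alpha(X)$, the Ces\`aro means of $\PPP_{jn}f$ have a uniform limit point $g\in\mathcal I$, and $(f,\mu)=(g,\mu)$ for all stationary~$\mu$. Therefore a linear combination of stationary measures that annihilates $\mathcal I$ is zero. Distinct ergodic measures are mutually singular, so their number is at most $\dim\mathcal I$.

Now let the supports contain zero, and choose $\e>0$ with $C_1(2\e)^\alpha\le\frac12$. By \eqref{diss}, there are a multiple $n_1$ of~$n$ and $p_0>0$ such that, with probability at least~$p_0$, all trajectories issued from $X$ satisfy $\|u_{n_1}\|\le\e$. Thus $\osc\PPP_{n_1}g\le(1-p_0)\osc g+p_0(2\e)^\alpha|g|_\alpha$. Taking $g=\PPP_{jn}f$, we obtain
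\[
\osc\PPP_{n_1+jn}f\le(1-p_0/2)\osc f+q^j|f|_\alpha.
\]
Together with \eqref{DF}, this shows that for large~$j$ the operator $\PPP_{n_1+jn}$ contracts the seminorm $\osc f+p_0(4C_1)^{-1}|f|_\alpha$ by the factor $1-p_0/4$. So $\osc\PPP_kf$ decays exponentially, which gives uniqueness and~\eqref{mix}.
\end{proof}

\subsection{Density of stabilising profiles}

\begin{theorem}\label{t:dens}
For any saturated profile $\varphi\in\OO$ there is a finite-dimensional subspace $\FF\subset\TT$ such that every neighbourhood of zero in $\FF$ contains a point~$s$ for which $\varphi+s$ is stabilising.
\end{theorem}

\begin{proof}
We fix a long word $\bw$ and bound the measure of the set of $s\in\FF$ for which $\bw\in\BB_n(\varphi+s)$. The solutions of \eqref{bad} are split into exponentially many classes, within which the equations can be linearised. In a suitable time window of length~$L$, the constraints $(\psi_j,b_{\varphi+s}(z_j))=0$ then confine $s$ to a thin neighbourhood of a subspace whose codimension is at least $L-2d$. Neither $d$ nor the rate of growth of the number of classes depends on~$L$, so a large $L$ makes the total measure small.

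\smallskip
{\it Step 1: Choice of constants}. Put $K=120C_0$ and $K_1=48C_0$. Let $d$ be given by Lemma~\ref{l:gram} for this $K$ and the sequence $\e_i$ in~\eqref{sing}.

There is an integer $Q$ with the following property, uniformly in the profile from~$\OO$ and in the other parameters. The image of any subset of~$X$ of diameter $\le\rho$ under a map $u\mapsto T(\nu,u,\omega)$ is a union of $Q$ sets of diameter $\le e^{-K}\rho$, and so is the image of any subset of~$H$ of diameter $\le\rho$ under an operator $A(z)^*$. For $T$ this holds because it is Lipschitz from $X$ to~$V$, and for $A^*$ it follows from~\eqref{sing}. (This covering device is standard in the theory of attractors; cf.~\cite{EMZ00}.) Choose an integer $L$ such that
\begin{equation}\label{L}
Q^2e^{-K(L/2-d-2)}\le(4R^2)^{-6},
\end{equation}
and put
\[
\varrho=\beta/(32RL^2),\qquad M=2e^{K_1L},\qquad\kappa=1/(2C_*+2).
\]
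Here $C_*$ is the constant in \eqref{y} below. It depends only on the system, on~$R$, and on~$L$, and not on the space $\FF$ that we construct next. We say that $L$ real numbers are \emph{separated} if their distances from zero and from each other are at least~$\varrho$.

\smallskip
{\it Step 2: The space of perturbations}. The derivative of $T_{\varphi+s}(z)$ with respect to $s$ in a direction $\sigma\in\TT$ is
\[
W_s^\sigma(z)=\xi\,Y_{\varphi+s}(z)\sigma.
\]
A \emph{configuration} is a family $(z_i,\psi_i)\in Z\times H$, $1\le i\le L$, in which the $z_i$ have the same~$\nu$, their components $\xi_i$ are separated, and
\begin{equation}\label{conf}
\|\psi_i\|\le M,\qquad\|A_\varphi(z_i)^*\psi_i\|\ge M^{-1}.
\end{equation}
With the weak topology for the $\psi_i$, the configurations form a compact set. We claim that there are a finite-dimensional space $\FF\subset\TT$, a neighbourhood $U_0$ of zero in~$\FF$, and finitely many linear maps $\iota:\R^L\to\FF$ such that, for any configuration and any $s\in U_0$, one of these maps satisfies
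\begin{equation}\label{flex}
[W_s^{\iota y}]\le\kappa|y|,\qquad\Bigl|\bigl((\psi_i,\p_\xi W_s^{\iota y}(z_i))\bigr)_{i=1}^L-y\Bigr|\le\kappa|y|\quad\text{for all }y\in\R^L.
\end{equation}

Multiplication by $c(\nu)\xi$ is bounded for $\|\cdot\|_Z$, so by (S1) it preserves attainability. By the Weierstrass theorem, $f(c(\nu)\xi)Y_\varphi(z)\chi$ is attainable for all $f\in C^\infty(\R)$ and $\chi\in\TT$. Fix a configuration, and let $\bar c$ be the corresponding value of~$c(\nu)$. By (S2), there are $\chi_j\in\TT$ with $(\psi_j,Y_\varphi(z_j)\chi_j)=1$. The numbers $\bar c\,\xi_i$ are distinct and non-zero, so there are smooth functions $f_j$ with arbitrarily small supremum norm such that
\[
f_j(\bar c\,\xi_i)=0,\qquad\bar c\,\xi_if_j'(\bar c\,\xi_i)=\delta_{ij}.
\]
For $F_j(z)=\xi f_j(c(\nu)\xi)Y_\varphi(z)\chi_j$, the quantity $[F_j]$ is then as small as we wish, while $(\psi_i,\p_\xi F_j(z_i))=\delta_{ij}$. By attainability, $F_j$ can be approximated in $\|\cdot\|_Z$ by $W_0^{\sigma_j}$ with $\sigma_j\in\TT$. Hence $\iota y=\sum y_j\sigma_j$ satisfies \eqref{flex} for $s=0$ with $\kappa/3$ in place of~$\kappa$. The same map works, with $\kappa/2$, for all nearby configurations. Take a finite cover, and let $\FF$ be the sum of the images of the resulting maps. Continuity in~$s$ completes the proof of the claim.

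We identify $\FF$ with $\R^m$. Let $U\subset U_0$ be any cube centred at zero, so small that $\varphi+U\subset\OO$ and $\|A_{\varphi+s}-A_\varphi\|\le M^{-2}$ on~$Z$ for $s\in U$. From now on, $C$ and the constants in $O(\cdot)$ may depend on everything chosen so far, but not on the integer $N\ge L$ or on the word~$\bw$. Put
\[
n=6N,\qquad\delta=e^{-KN},\qquad\Lambda=e^{C_0n}=\delta^{-1/20}.
\]
A word $\bw\in\Omega^n$ is \emph{admissible} if $\xi_{k+1},\dots,\xi_{k+L}$ are separated for all integers $k\in[2N,3N]$ with at most $N/4$ exceptions. A given $k$ is exceptional with probability at most $2R\varrho L^2$. By Markov's inequality, for all $p\in\PP_R$,
\begin{equation}\label{adm}
\IP_p\{\bw\text{ is not admissible}\}\le16R\varrho L^2=\beta/2.
\end{equation}
In Steps 3--6 we prove that, for every admissible word,
\begin{equation}\label{sard}
\operatorname{Leb}\{s\in U:\bw\in\BB_n(\varphi+s)\}\le C(4R^2)^{-n}.
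\end{equation}

{\it Step 3: Splitting into classes}. Fix an admissible word. By a \emph{solution} we mean a collection $(s,\nu,(u_j),(\psi_j))$ with $s\in U$ that satisfies \eqref{bad} for the profile $\varphi+s$. By \eqref{sing}, any solution satisfies
\begin{equation}\label{psi}
\Lambda^{-2}\le\|\psi_j\|\le\Lambda,\quad0\le j\le n.
\end{equation}
We split the solutions into at most $C\delta^{-m-2}Q^{2N}$ classes in such a way that any two solutions of one class satisfy, for $N\le j\le5N$,
\begin{equation}\label{class}
|s-s'|\le C\delta,\quad|\nu-\nu'|\le\delta^2,\quad\|u_j-u_j'\|\le C\delta\Lambda,\quad\|\psi_j-\psi_j'\|\le C\delta\Lambda^4.
\end{equation}

First divide $U\times[R^{-1},R]$ into $C\delta^{-m-2}$ cells whose sides are at most $\delta$ in~$s$ and $\delta^2$ in~$\nu$. Two trajectories with parameters in one cell satisfy
\[
\|u_j-u_j'\|\le e^{C_0}\|u_{j-1}-u_{j-1}'\|+C\delta.
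\]
Pick one point in each cell. The image of~$X$ after $N$ steps with these parameters is a union of $Q^N$ sets of diameter $\le C\delta$, and for any solution from the cell, $u_N$ is within $C\delta e^{C_0N}$ of one of them. Subdividing accordingly, we obtain the bound on $u_j-u_j'$ for $N\le j\le n$.

Within one of the resulting groups, the operators $A_{\varphi+s}(z_j)$ with $j>N$ differ by at most $C\delta\Lambda$. Their products therefore differ by at most $Cn\delta\Lambda^2\le C\delta\Lambda^3$. Pick one solution in the group. The product of its last $N$ adjoint operators maps the unit ball onto a union of $Q^N$ sets of diameter $\le2\delta$, and for any solution of the group, $\psi_{5N}$ is within $C\delta\Lambda^3$ of one of them. Subdividing once more, we get $\|\psi_{5N}-\psi_{5N}'\|\le C\delta\Lambda^3$. The last bound in \eqref{class} follows from this and~\eqref{psi}.

\smallskip
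{\it Step 4: Choice of a window}. Fix a class and a reference solution in it, marked by bars. Put $\bar z_j=(\bar\nu,\bar u_{j-1},\omega_j)$, $A_j=A_{\varphi+\bar s}(\bar z_j)$, $b_j=b_{\varphi+\bar s}(\bar z_j)$, and $W^\sigma=W_{\bar s}^\sigma$. We claim that some integer $k\in[2N,3N]$ has the following properties.
\begin{itemize}
\item[\bf(a)] The numbers $\xi_{k+1},\dots,\xi_{k+L}$ are separated.
\item[\bf(b)] $\|\bar\psi_j\|\le e^{K_1(j-k)}\|\bar\psi_k\|$ for $k\le j\le n$.
\item[\bf(c)] There is an orthogonal projection $P$ with $\dim\ker P<d$ such that
\[
\|PA_k\cdots A_{j+1}\|\le2e^{-K(k-j)}\quad\text{for }N\le j\le k.
\]
\item[\bf(d)] There is an orthogonal projection $P'$ with $\dim\ker P'<d$ such that
\[
\|P'A_{k+L+1}^*\cdots A_j^*\|\le2e^{-K(j-k-L)}\quad\text{for }k+L\le j\le5N.
\]
\end{itemize}
There are $N+1$ candidates, so it suffices to show that each property excludes at most $N/4$ of them. For (a), this is admissibility. For (c) and~(d), apply Lemma~\ref{l:gram} to $A_{N+1},\dots,A_{5N}$ and to $A_{5N}^*,\dots,A_{N+1}^*$. For (b), we use the argument of Pliss's lemma. The numbers $t_i=C_0+\log(\|\bar\psi_i\|/\|\bar\psi_{i-1}\|)$ are non-negative, and their sum is at most $(C_0+1)n\le12C_0N$. If (b) fails at~$k$, then $t_{k+1}+\dots+t_j>K_1(j-k)$ for some $j>k$. Proceeding from left to right, we cover all such $k$ by disjoint intervals $[k,j)$ of this kind. Their total length is at most $12C_0N/K_1=N/4$.

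Put $\hat\psi_j=\bar\psi_j/\|\bar\psi_k\|$. For $k<j\le k+L$, we have $\|\hat\psi_j\|\le M/2$ and $\|A_j^*\hat\psi_j\|=\|\hat\psi_{j-1}\|\ge e^{-C_0L}\ge2/M$. By the choice of~$U$, the family $(\bar z_j,\hat\psi_j)_{k<j\le k+L}$ is a configuration. Let $\iota$ be the corresponding map in \eqref{flex} for $s=\bar s$.

\smallskip
{\it Step 5: Linearisation}. For any solution of the class, put
\[
\sigma=s-\bar s,\qquad v_j=u_j-\bar u_j,\qquad w_j=(\psi_j-\bar\psi_j)/\|\bar\psi_k\|.
\]
By Taylor's formula, \eqref{psi}, and~\eqref{class}, for $N<j\le5N$ we have
\begin{align}
v_j&=A_jv_{j-1}+W^\sigma(\bar z_j)+O(\delta^{3/2}),\label{v}\\
w_{j-1}&=A_j^*w_j+g_j,\qquad g_j=\bigl(A_j'v_{j-1}+D_uW^\sigma(\bar z_j)\bigr)^*\hat\psi_j+O(\delta^{3/2}),\label{w}\\
0&=(w_j,b_j)+(\hat\psi_j,b_j'v_{j-1})+(\hat\psi_j,\p_\xi W^\sigma(\bar z_j))+O(\delta^{3/2}).\label{obs}
\end{align}
Here $A_j'$ and $b_j'$ are the derivatives in $u$ of $A_{\varphi+\bar s}$ and $b_{\varphi+\bar s}$ at~$\bar z_j$. The norms of $A_j$, $b_j$, $A_j'$, $b_j'$ are bounded independently of~$\FF$. The remainders are in fact $O(\delta^2\Lambda^7)$, and $\Lambda^7\le\delta^{-1/2}$. For the same reason,
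\begin{equation}\label{ends}
\delta\|v_N\|+\delta\|w_{5N}\|=O(\delta^{3/2}).
\end{equation}

Let $x=\bigl((I-P)v_k,(I-P')w_{k+L}\bigr)$. This vector belongs to the space $\ker P\times\ker P'$, of dimension less than~$2d$. We say that a quantity has \emph{order}~$h$ if it equals
\[
\mathcal Jx+\mathcal R\sigma+O(h\delta^{3/2}),\qquad\|\mathcal R\sigma\|\le C'h\,[W^\sigma],
\]
where $\mathcal J$ and $\mathcal R$ are linear maps determined by the reference solution and~$k$, and $C'$ depends only on the system, $R$, and~$L$. No bound on $\mathcal J$ is required. By~\eqref{v},
\[
Pv_k=PA_k\cdots A_{N+1}v_N+\sum_{j=N+1}^kPA_k\cdots A_{j+1}\bigl(W^\sigma(\bar z_j)+O(\delta^{3/2})\bigr).
\]
Since $k\ge2N$, property (c) and \eqref{ends} show that $v_k$ has order~$1$. By \eqref{v} and~(b), for $k<j\le5N$ the vector $v_j$ has order $e^{C_0(j-k)}$ and $g_j$ has order $e^{(C_0+K_1)(j-k)}$. Next, by~\eqref{w},
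\[
P'w_{k+L}=P'A_{k+L+1}^*\cdots A_{5N}^*w_{5N}+\sum_{j=k+L+1}^{5N}P'A_{k+L+1}^*\cdots A_{j-1}^*g_j.
\]
Since $k+L\le4N$ and $K>C_0+K_1+1$, property (d) and \eqref{ends} show that $w_{k+L}$ has order~$1$. By \eqref{w}, so do all $w_j$ with $k<j\le k+L$. The first two terms in \eqref{obs} therefore have order~$1$ for these~$j$. Writing $\mathcal M\sigma\in\R^L$ for the vector of the third terms, we arrive at
\begin{equation}\label{y}
\mathcal Jx+(\mathcal M+\mathcal R)\sigma=O(\delta^{3/2})\quad\text{in }\R^L,\qquad|\mathcal R\sigma'|\le C_*[W^{\sigma'}]\quad\text{for all }\sigma'\in\FF.
\end{equation}

{\it Step 6: The measure estimate}. By \eqref{flex} and the choice of~$\kappa$, we have $\|(\mathcal M+\mathcal R)\iota-I\|\le\frac12$. Let $\mathcal W\subset\R^L$ be the orthogonal complement of the image of~$\mathcal J$, so that $\dim\mathcal W\ge L-2d$. Let $\mathcal N:\FF\to\mathcal W$ be the composition of $\mathcal M+\mathcal R$ with the orthogonal projection onto~$\mathcal W$. Then $\mathcal N$ has a right inverse of norm at most $2\|\iota\|\le C$, and \eqref{y} gives $\mathcal N\sigma=O(\delta^{3/2})$. Thus $\sigma$ lies within $C\delta^{3/2}$ of the subspace $\ker\mathcal N$, whose codimension is at least $L-2d$. Since also $|\sigma|\le C\delta$, the values of $s$ that occur in one class lie in a set of measure at most $C\delta^{m+L/2-d}$. Summing over the classes, we bound the left-hand side of \eqref{sard} by $C\delta^{L/2-d-2}Q^{2N}$. Now \eqref{sard} follows from~\eqref{L}.

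\smallskip
{\it Step 7: Conclusion}. Let $\BB_n'(s)$ be the set of admissible words in $\BB_n(\varphi+s)$. Since $\mathfrak m(\Omega)=2R$, Lemma~\ref{l:open}, Fubini's theorem, and \eqref{sard} give
\[
\int_UR^n\mathfrak m^n(\BB_n'(s))\dd s\le C2^{-n}.
\]
For large $N$, there is thus $s\in U$ such that $\IP_p(\BB_n'(s))\le\beta/4$ for all $p\in\PP_R$. By \eqref{adm}, the profile $\varphi+s$ is stabilising. As $U$ can be arbitrarily small, the theorem is proved.
\end{proof}

\section{The Navier--Stokes system with boundary data}\label{s2}

\subsection{Resolving operator and its linearisation}\label{s2.1}
From now on, $H$ is the space of divergence-free fields in $L^2(D,\R^2)$ that are tangent to~$\p D$, and $V=H\cap H_0^1$. Let $G$ be the space of fields
\[
\eta\in L^2(J,H^{5/2}(\p D))\cap H^1(J,H^{1/2}(\p D))
\]
that are supported in $\overline\Sigma_0$ and have, at each time, zero flux through each component of~$\p D$. Let $\XX$ be the space of divergence-free fields in $L^2(J,H^2)\cap H^1(J,L^2)$. These are the spaces used in~\cite{Shi21}. For $u_0\in H$ and $\eta\in G$, equation \eqref{NS} has a unique solution on~$J$ with initial state~$u_0$ and boundary value~$\eta$; see \cite[Proposition~2.1 and Remark~2.2]{Shi21}. We denote it by $\boldsymbol S_\nu(u_0,\eta)$, and its value at $t=1$ by $S_\nu(u_0,\eta)$. The following facts are standard.

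\begin{proposition}\label{p:wp}
The map $S$ has the regularity and dissipativity properties of Section~\ref{s1.1}. The map $\boldsymbol S_\nu:V\times G\to\XX$ is Lipschitz on bounded sets.
\end{proposition}

\begin{proof}
We use Hopf's extension~\cite[Section~4.4]{Shi21}. For any $\e>0$, there is a continuous linear map $\eta\mapsto\tilde\eta$ from $G$ to $L^2(J,H^3)\cap H^1(J,H^1)$, acting at each time separately, such that $\tilde\eta$ is divergence-free, equals $\eta$ on~$\Sigma$, and satisfies
\[
|(\langle v,\nabla\rangle\tilde\eta(t),v)|\le\e\|\eta\|_G\|\nabla v\|^2\quad\text{for }v\in V.
\]
The field $v=u-\tilde\eta$ coincides with $u$ at $t=0$ and $t=1$. If $\e$ is small in terms of the number $\rho$ in~\eqref{diss}, then
\[
\p_t\|v\|^2+\nu\|\nabla v\|^2\le C\bigl(\|(\nu\Delta-\p_t)\tilde\eta\|^2+\|\tilde\eta\|_{L^4}^4\bigr),
\]
and \eqref{diss} follows from the Poincar\'e and Gronwall inequalities. The equation for $v$ is polynomial in $(\nu,v,\eta)$, so the implicit function theorem gives smooth dependence on $(\nu,u_0,\eta)$. Each derivative of~$v$ solves the linearised equation, with a source built from derivatives of lower order. It is bounded by induction, using the energy estimate and the usual estimate of $\sqrt t\,v$ in $L^\infty(J,V)\cap L^2(J,H^2)$; cf.~\cite[Chapter~1]{BV92}. The last assertion is contained in the proof of \cite[Proposition~2.1]{Shi21}.
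\end{proof}

The linearisation around $u=\boldsymbol S_\nu(u_0,\eta)$ and its adjoint are
\begin{gather}
\p_tv-\nu\Delta v+\diver(u\otimes v+v\otimes u)+\nabla q=0,\quad\diver v=0,\label{lin}\\
\p_t\psi+\nu\Delta\psi+2(\DD\psi)u=\nabla\pi,\quad\diver\psi=0,\quad\psi\bigr|_{\p D}=0,\quad\psi(1)=g,\label{adj}
\end{gather}
where $\DD\psi$ is the symmetric part of $\nabla\psi$ and $g\in H$. In particular, $\psi(0)=(D_uS_\nu)^*g$.

In the rest of this section, $\nu$, $\nu^{-1}$, and $\|u_0\|$ are bounded, $\eta$ varies in a bounded subset of~$\EE$, and $\|g\|\le1$. All estimates are uniform in these data. By parabolic regularity (see, e.g.,~\cite{Tem82}), for any $0<t'<t''<1$ the function $u$ is bounded in $C^\infty([t',1]\times\overline D)$, and $\psi$ is bounded in $C^\infty([t',t'']\times\overline D)$. By the energy estimate, $\psi$ is bounded in $L^2(J,V)$, and $\|\psi(0)\|\le C\|\psi(t)\|$ for $t\in J$.

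Fix a rectangle $\Sigma_1=(t_0,t_1)\times\Gamma$ with closure in~$\Sigma_0$, where $\Gamma$ is an open arc. Near~$\Gamma$ we use the arc length~$x$ and the distance~$y$ to the boundary as coordinates. Let $\bt$ and $\bn$ be the corresponding unit vectors, so that $\bn$ points inwards. The metric is $h^2\mathrm dx^2+\mathrm dy^2$ with $h=1+O(y)$. Subscripts $\tau$ and~$n$ denote the components of a field. We put
\[
\TT=C_0^\infty(\Sigma_1),\qquad\varpi_j=\p_y^j\psi_\tau\bigr|_{y=0},\quad j=1,2,
\]
and identify $\chi\in\TT$ with the field $\chi\bt\in\EE_\tau$. Multiplying \eqref{lin} by $\psi$ and integrating by parts, we find
\begin{equation}\label{first}
(g,D_\eta S_\nu\,\chi)=\nu\int_{\Sigma_1}\chi\varpi_1\dd x\dd t.
\end{equation}
The second derivative in $\eta$ solves \eqref{lin} with zero initial and boundary data and the source $-\diver(v\otimes v'+v'\otimes v)$. Here $v$ and $v'$ solve \eqref{lin}, vanish at $t=0$, and have the boundary values $\chi$ and~$\chi'$. Hence
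\begin{equation}\label{second}
\bigl(g,D^2_\eta S_\nu[\chi,\chi']\bigr)=2\int_{J\times D}v\cdot(\DD\psi)v'.
\end{equation}

\subsection{Interaction of two boundary waves}
For $\chi\in\TT$ and an integer $k\ge1$, let
\[
\chi^k=\chi\cos\vartheta,\qquad\vartheta=kx+k^2t.
\]
Since $\varpi_1$ is smooth, integration by parts in \eqref{first} gives the second of the estimates
\begin{equation}\label{wave}
\|\chi^k\|_G=O(k^3),\qquad\|D_\eta S_\nu\,\chi^k\|=O(k^{-j})\quad\text{for every }j\ge1.
\end{equation}
Thus a single short wave has almost no effect. Two waves together have a much larger one.

\begin{proposition}\label{p:stream}
There are positive continuous functions $m_1(\nu)$ and $m_2(\nu)$ such that, for any $\theta,\chi\in\TT$,
\begin{equation}\label{stream}
\bigl(g,D_\eta^2S_\nu[\theta^k,\chi^k]\bigr)=\frac{m_1}k\int_{\Sigma_1}\theta\chi\varpi_1+\frac{m_2}{k^2}\int_{\Sigma_1}\theta\chi\varpi_2+O\bigl(\epsilon k^{-2}+k^{-3}\bigr),
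\end{equation}
where $\epsilon$ is the maximum of $|\varpi_1|+|\p_x\varpi_1|$ on $\supp\theta\cup\supp\chi$.
\end{proposition}

\begin{proof}
{\it Step 1: Boundary layer}. Let $\lambda=\lambda_1+i\lambda_2$ be the square root of $1+i/\nu$ with $\lambda_1>1$ and $\lambda_2>0$, and put
\[
f(r)=\frac{e^{-r}-e^{-\lambda r}}{\lambda-1},\qquad\text{so that }f(0)=0,\ f'(0)=1.
\]
The velocity $e^{i\vartheta}(f'(ky),-if(ky))$ and the pressure $k(\lambda-1)^{-1}e^{i\vartheta-ky}$ solve the Stokes system in the flat half-plane $y>0$. Take a cut-off function $\varsigma(y)$ equal to~$1$ near zero and supported in the range of the coordinates, and define
\begin{gather*}
\Phi=k^{-1}\chi\varsigma\re\bigl(e^{i\vartheta}f(ky)\bigr),\qquad\tilde v=\p_y\Phi\,\bt-h^{-1}\p_x\Phi\,\bn,\\
\tilde q=k\chi\varsigma\re\bigl((\lambda-1)^{-1}e^{i\vartheta-ky}\bigr).
\end{gather*}
The field $\tilde v$ is divergence-free and equals $\chi^k\bt$ on the boundary.

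By a \emph{layer function} we mean a finite sum of terms $k^{-j}a(t,x,y)P(ky)e^{-\lambda'ky}$, where $j\ge0$, $\lambda'\in\{1,\lambda\}$, $P$ is a polynomial, and $a$ is smooth and supported in $\supp\chi\times\supp\varsigma$. Layer functions are $O(e^{-ky/2})$. Their class is preserved by $\p_t$, $\p_x$, $k^{-1}\p_y$, and by multiplication by $ky$ or by a smooth function. We have
\begin{equation}\label{layer}
\tilde v=\re\Bigl\{e^{i\vartheta}\Bigl(\chi\varsigma\bigl(f'(ky)\bt-if(ky)\bn\bigr)+k^{-1}F_1\Bigr)\Bigr\}
\end{equation}
with a layer function~$F_1$. Substitute $(\tilde v,\tilde q)$ into the left-hand side of~\eqref{lin}. The operators $\Delta$ and $\nabla$ differ from their flat counterparts by terms of lower order and by terms containing a factor~$y$, and the terms with~$u$ are of first order. Hence the contributions of size $k^2$ cancel, and the residual has the form $\mathsf r=k\re(e^{i\vartheta}F)$ with a layer function~$F$.

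\smallskip
{\it Step 2: Estimate of the error}. Let $v$ be the solution of \eqref{lin} with boundary value $\chi^k$ and zero initial value, and put $w=v-\tilde v$. Then $w$ solves \eqref{lin} with the source $-\mathsf r$, and it vanishes on~$\p D$ and for $t\le t_0$. We claim that
\begin{equation}\label{err}
\|w\|_{L^2(J\times D)}\le Ck^{-3/2}.
\end{equation}
Let $\phi$ solve \eqref{adj} on $[t_0,1]$ with $g=0$ and with $-w$ added to the right-hand side. Since $u$ is bounded there, $\|\phi\|_{L^2(t_0,1;H^2)}\le C\|w\|_{L^2}$. Moreover, $\|w\|^2_{L^2}=-\int\mathsf r\cdot\phi$. Write $ke^{i\vartheta}=-i\p_xe^{i\vartheta}$ and integrate by parts in~$x$. As $\phi$ and $\p_x\phi$ vanish at $y=0$, Hardy's inequality gives
\[
\|w\|_{L^2}^2\le C\int e^{-ky/2}\bigl(|\phi|+|\p_x\phi|\bigr)\le C\|ye^{-ky/2}\|_{L^2}\|\phi\|_{L^2(t_0,1;H^2)},
\]
where the integral is over the coordinate patch. This proves~\eqref{err}. For $t>t_1$, the field $w$ solves the homogeneous problem. By the smoothing property, it is $O(k^{-3/2})$ also in $L^\infty(t_2,1;V)$, where $t_2=(1+t_1)/2$.

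\smallskip
{\it Step 3: The main term}. Let $v'=\tilde v'+w'$ be the analogous decomposition for~$\theta^k$. We insert both decompositions in~\eqref{second}. The function $\DD\psi$ is bounded on $[t_0,t_2]\times D$ and is bounded in $L^2(J\times D)$. By Step~2 and the embedding $V\subset L^4$, the term with $w$ and~$w'$ is $O(k^{-3})$. On the supports of $\tilde v$ and~$\tilde v'$, we have $|\DD\psi|\le C(\epsilon+y)$. The two mixed terms are therefore at most
\[
C\|(\epsilon+y)e^{-ky/2}\|_{L^2}\,k^{-3/2}\le C(\epsilon k^{-2}+k^{-3}).
\]

It remains to compute the term with $\tilde v$ and~$\tilde v'$. The relation $\p_x\psi_\tau+\p_y(h\psi_n)=0$ gives $\psi_n=-\frac12y^2\p_x\varpi_1+O(y^3)$, and this expansion can be differentiated. Consequently,
\begin{gather*}
2(\DD\psi)_{\tau n}=h\,\p_y(h^{-1}\psi_\tau)+h^{-1}\p_x\psi_n=\varpi_1+y\varpi_2+O(\epsilon y+y^2),\\
(\DD\psi)_{nn}=-(\DD\psi)_{\tau\tau}=\p_y\psi_n=O(\epsilon y+y^2).
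\end{gather*}
By \eqref{layer},
\[
\tilde v_\tau\tilde v_n'+\tilde v_n\tilde v_\tau'=\theta\chi\Bigl(-\im(f'\bar f)(ky)+\im\bigl(e^{2i\vartheta}(ff')(ky)\bigr)\Bigr)+O(k^{-1}e^{-ky/2}).
\]
All the remainders, including the one caused by the area element~$h$, contribute $O(\epsilon k^{-2}+k^{-3})$. The term with $e^{2i\vartheta}$ contributes $O(k^{-3})$ after integrations by parts in~$x$. Integrating the remaining term in~$y$, we obtain \eqref{stream} with
\[
m_j=-\int_0^\infty r^{j-1}\im(f'\bar f)\dd r=\frac1{|\lambda-1|^2}\Bigl(\frac{\lambda_2}{(2\lambda_1)^j}-\im\frac{\lambda-1}{(\lambda+1)^j}\Bigr),\quad j=1,2.
\]
Since $\lambda_1^2-\lambda_2^2=1$, we have $|\lambda\pm1|^2=2\lambda_1(\lambda_1\pm1)$, and these expressions reduce to
\[
m_1=\frac{\lambda_2}{4\lambda_1^2(\lambda_1+1)}>0,\qquad m_2=\frac{3\lambda_2}{8\lambda_1^3(\lambda_1+1)}>0.\qedhere
\]
\end{proof}

\section{Exponential mixing with one random boundary mode}\label{s3}

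\subsection{Main result}
We return to problem \eqref{NS}, \eqref{BC} under the following assumption.

\medskip
{\bf Structure of the noise.} {\sl We have $\eta_k=\xi_k\varphi+\zeta_k$, where $\varphi\in G$ is deterministic and all the variables $\xi_k,\zeta_k$ are independent. The $\xi_k$ are real and have a compactly supported density~$p$ of bounded variation. The $\zeta_k$ have a law~$\ell$ with compact support in~$\EE$.}

\medskip
The states $u(k)$ form a Markov chain in~$H$ of the form~\eqref{rds}. Let $E$ be one of four spaces: $\EE$ or $\EE_\tau$ with the $C^\infty$ topology, or the closure of either of them in~$G$ with the norm of~$G$.

\begin{theorem}\label{t:main}
For any law $\ell$ as above, there is a dense $G_\delta$ set $\mathcal G\subset E$ such that the following assertions hold for every $\varphi\in\mathcal G$, every $\nu>0$, and every density~$p$ as above.
\begin{itemize}
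\item[\bf(a)] The chain $u(k)$ has finitely many ergodic stationary measures.
\item[\bf(b)] If the supports of $p$ and $\ell$ contain zero, then the stationary measure is unique. Moreover, there are $\boldsymbol\mu\in\PP(\XX)$ and $C,\gamma>0$ such that, for any $V$-valued random initial state $u_0$ independent of the noise,
\begin{equation}\label{main}
\|\mathcal D(\boldsymbol u_k)-\boldsymbol\mu\|_L^*\le C\bigl(1+\E\|u_0\|\bigr)e^{-\gamma k},\quad k\ge1,
\end{equation}
where the distance is taken over~$\XX$.
\end{itemize}
For any $R\ge1$, the set of profiles for which {\rm(a)} and~{\rm(b)} hold for all $\nu\in[R^{-1},R]$ and $p\in\PP_R$ contains an open dense subset of~$E$.
\end{theorem}

The Main Theorem is the case $\ell=\delta_0$, since $\XX$ is continuously embedded in $C(J,L^2)$. (If $u_0$ only belongs to~$H$, apply \eqref{main} from time~$1$ and use~\eqref{diss}.)

\begin{remark}
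The noise in \cite[Theorem~3.1]{Shi21} is $\sum_jb_j\xi_{jk}\varphi_j$, and it is assumed there that $b_j\ne0$ for $j\le N_\nu$. Take for $\zeta_k$ the sum over $j\ge2$. If the law of this sum has compact support in~$\EE$ (in particular, if it vanishes), then for a generic~$\varphi_1$ the condition $b_1\ne0$ suffices, whatever the viscosity.
\end{remark}

\subsection{Proof of Theorem~\ref{t:main}}
Let $E_0$ be that one of the spaces $\EE$, $\EE_\tau$ from which $E$ was obtained. In Steps 1--3 we fix $R$ and use the notation of Section~\ref{s1}, with the space $\TT$ of Section~\ref{s2.1} and $c(\nu)=m_1(\nu)/\nu$. We show that the saturated profiles are residual in $E_0\cap\OO$. This set is open in a Fr\'echet space, so they are then dense in it.

\smallskip
{\it Step 1: Adding a wave to the profile}. For $\varphi\in E_0\cap\OO$, $\theta\in\TT$, and an integer $l\ge15$, put
\[
\varphi_k=\varphi+k^{-l}\theta^k.
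\]
Since $\|\theta^k\|_{C^j}=O(k^{2j})$, we can choose $l$ so that $\varphi_k$ lies in a prescribed neighbourhood of $\varphi$ in~$E_0$ for all large~$k$. By \eqref{wave},
\begin{equation}\label{close}
\|Y_{\varphi_k}(z)-Y_\varphi(z)\|+\|A_{\varphi_k}(z)-A_\varphi(z)\|=O(k^{3-l}).
\end{equation}
For $\chi\in\TT$, Taylor's formula and \eqref{wave} give
\begin{align}
k^l\,Y_{\varphi_k}(z)\chi^k&=k^l\,Y_\varphi(z)\chi^k+\xi\,D_\eta^2S_\nu[\theta^k,\chi^k]+O(k^{9-l})\notag\\
&=\xi\,D_\eta^2S_\nu[\theta^k,\chi^k]+O(k^{-3}),\label{taylor}
\end{align}
where the second derivative is taken at $(u,\xi\varphi+\zeta)$. These estimates are uniform for $\nu\in[R^{-1},R]$, $\zeta\in\KK$, and $(u,\xi)$ in any bounded subset of $H\times\R$.

\smallskip
{\it Step 2: Condition {\rm(S1)}}. For $\chi\in\TT$ and an integer $M\ge1$, consider the set of $\varphi\in E_0\cap\OO$ for which there is $\chi'\in\TT$ with
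\[
\|Y_\varphi\chi'-c(\nu)\xi\,Y_\varphi\chi\|_Z<M^{-1}.
\]
This set is open. It suffices to prove that it is dense: (S1) holds on the intersection of these sets over all $M$ and all $\chi$ in a countable subset of~$\TT$ that is dense for the norm of~$G$.

Given $\varphi$, take $\theta=1$ on $\supp\chi$ and put
\[
F_k(z)=Y_{\varphi_k}(z)\bigl(k^{l+1}\chi^k\bigr)-c(\nu)\xi\,Y_{\varphi_k}(z)\chi.
\]
By \eqref{stream} and~\eqref{first}, we have $kD_\eta^2S_\nu[\theta^k,\chi^k]=c(\nu)D_\eta S_\nu\,\chi+O(k^{-1})$ in~$H$. Together with \eqref{close} and~\eqref{taylor}, this shows that $F_k=O(k^{-1})$ when $(u,\xi)$ is bounded. By the regularity of~$S$, the derivatives of $F_k$ in $(u,\xi)$ of any fixed order~$j$ are $O(k^{l+4})$ on bounded sets. The interpolation inequality for functions on a unit segment now shows that the first derivatives are $O(k^{-1+(l+5)/j})$. Taking $j>l+5$, we get $\|F_k\|_Z\to0$. So $\varphi_k$ belongs to our set for large~$k$.

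\smallskip
{\it Step 3: Condition {\rm(S2)}}. Let $\mathcal N_M$ be the set of $\varphi\in E_0\cap\OO$ for which there are $z\in Z$ and $g\in H$ such that
\begin{equation}\label{NM}
|\xi|\ge M^{-1},\quad\|g\|\le1,\quad\|A_\varphi(z)^*g\|\ge M^{-1},\quad g\perp Y_\varphi(z)\TT.
\end{equation}
Condition (S2) holds outside $\bigcup_M\mathcal N_M$. By weak compactness, as in Lemma~\ref{l:open}, each $\mathcal N_M$ is closed. Suppose that $\mathcal N_M$ has an interior point~$\varphi$. Take $\theta\in\TT$ equal to~$1$ on a rectangle $I'\times\Gamma'\subset\Sigma_1$, and choose $l$ so that $\varphi_k\in\mathcal N_M$ for large~$k$. Let $(z_k,g_k)$ satisfy \eqref{NM} for~$\varphi_k$. Let $\psi^{(k)}$ solve \eqref{adj} with $g=g_k$ along the trajectory $u^{(k)}$ defined by $z_k$ and the \emph{unperturbed} profile~$\varphi$.

By \eqref{first}, \eqref{close}, and the orthogonality in~\eqref{NM},
\[
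\Bigl|\int_{\Sigma_1}\chi\varpi_1^{(k)}\Bigr|\le Ck^{3-l}\|\chi\|_G\le Ck^{-12}\|\chi\|_{C^3}\quad\text{for all }\chi\in\TT.
\]
Take for $\chi$ a non-negative bump of unit mass supported in a disc of radius~$k^{-2}$, so that $\|\chi\|_{C^3}=O(k^{10})$. Since $\varpi_1^{(k)}$ is bounded in~$C^1$, we find that
\begin{equation}\label{small}
\varpi_1^{(k)}=O(k^{-2})\quad\text{uniformly on compact subsets of }\Sigma_1.
\end{equation}
Along a subsequence, the viscosities converge, and $(u^{(k)},\psi^{(k)})$ converges in $C^\infty([t_0,t_1]\times\overline D)$ to a pair $(u,\psi)$. The limit satisfies the equations and the boundary condition in~\eqref{adj}. By \eqref{close} and~\eqref{NM}, we have $\|\psi^{(k)}(0)\|\ge(2M)^{-1}$ for large~$k$. Since $\|\psi^{(k)}(0)\|\le C\|\psi^{(k)}(t)\|$, it follows that
\begin{equation}\label{nonzero}
\psi(t)\ne0\quad\text{for }t_0\le t\le t_1.
\end{equation}

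By \eqref{small}, the limit satisfies $\varpi_1=0$ on~$\Sigma_1$. Hence, for any fixed $\chi\in\TT$, the number $\epsilon$ in \eqref{stream} that corresponds to $\psi^{(k)}$ tends to zero. Since $\chi^k\in\TT$ and $|\xi_k|\ge M^{-1}$, relations \eqref{taylor} and \eqref{NM} show that the left-hand side of \eqref{stream} with $g=g_k$ is $O(k^{-3})$. By \eqref{small}, so is the first term on the right. Multiplying \eqref{stream} by $k^2$ and passing to the limit, we obtain $\int\theta\chi\varpi_2=0$ for all $\chi\in\TT$. Thus $\varpi_1=\varpi_2=0$ on $I'\times\Gamma'$. Proposition~\ref{p:uc} gives $\psi=0$ on $I'\times D$, which contradicts~\eqref{nonzero}. So each $\mathcal N_M$ is nowhere dense.

\smallskip
{\it Step 4: The set $\mathcal G$}. Let $\mathcal G_R$ be the set of profiles in $E$ that are stabilising for the given~$R$. It is open by Lemma~\ref{l:open}. The saturated profiles are dense in $E_0\cap\OO$, and $\TT\subset E_0$. By Theorem~\ref{t:dens}, $\mathcal G_R$ is dense in $\{\varphi\in E:\|\varphi\|_G<R\}$. Hence $\bigcup_{R'\ge R}\mathcal G_{R'}$ is open and dense in~$E$ for every~$R$, and we put
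\[
\mathcal G=\bigcap_{R\ge1}\ \bigcup_{R'\ge R}\mathcal G_{R'}.
\]
Any pair $(\nu,p)$ satisfies $\nu\in[R^{-1},R]$ and $p\in\PP_R$ for all large~$R$. Theorem~\ref{t:mix} now gives (a), the uniqueness in~(b), and \eqref{mix} for $\varphi\in\mathcal G$. It does the same on $\bigcup_{R'\ge R}\mathcal G_{R'}$ for the range of parameters in the last assertion of the theorem.

\smallskip
{\it Step 5: Convergence of trajectories}. Let $\boldsymbol\mu$ be the image of $\mu\otimes\mathcal D(\eta_1)$ under~$\boldsymbol S_\nu$. If $f$ is bounded and Lipschitz on~$\XX$, then by Proposition~\ref{p:wp} the function
\[
F(u)=\E f\bigl(\boldsymbol S_\nu(S_\nu(u,\eta_1),\eta_2)\bigr)
\]
is bounded and Lipschitz on~$X$, with a norm controlled by that of~$f$. We have $\E f(\boldsymbol u_k)=\E F(u(k-2))$ for $k\ge2$, and $(f,\boldsymbol\mu)=(F,\mu)$. A trajectory with a deterministic initial state is in~$X$ from a deterministic time $k_0\le C\log(2+\|u_0\|)$ onwards. By \eqref{mix}, the left-hand side of \eqref{main} is at most $Ce^{-\gamma(k-k_0)}$ for $k\ge k_0+2$. This bound is trivial for smaller~$k$. Decreasing $\gamma$ so that $e^{\gamma k_0}\le2+\|u_0\|$ and averaging over~$u_0$, we obtain~\eqref{main}.\qed

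\section{Appendix}

\subsection{Products of compact operators}
The next lemma is a finite-time substitute for the Oseledets splitting. Its proof is a variant of the volume contraction argument of~\cite{CF85}.

\begin{lemma}\label{l:gram}
For any $K>0$ and any positive sequence $\e_i\downarrow0$, there is an integer~$d$ with the following property. Let $A_1,\dots,A_n$ be operators in $H$ such that $s_i(A_j)\le\e_i$ for all $i,j$. Then, for all $k\in\{1,\dots,n\}$ with at most $n/16$ exceptions, there is an orthogonal projection $P$ such that $\dim\ker P<d$ and
\[
\|PA_k\cdots A_{j+1}\|\le2e^{-K(k-j)}\quad\text{for }0\le j\le k,
\]
the empty product being the identity.
\end{lemma}

\begin{proof}
Put $B_j=e^KA_j$ and $a_i=e^{2K}\e_i^2$. Since $a_i\to0$, there is $d$ such that
\begin{equation}\label{d}
\sum_{i=1}^d\log(2a_i)\le-16\,d\log(1+a_1).
\end{equation}
Define $G_0=I$ and $G_k=I+B_kG_{k-1}B_k^*$. Then
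\begin{equation}\label{gram}
G_k=\sum_{j=0}^k(B_k\cdots B_{j+1})(B_k\cdots B_{j+1})^*,
\end{equation}
and $G_k-I$ is compact and non-negative. We have $s_i(G_k)=1+h_i$, where $h_i=s_i(B_kG_{k-1}^{1/2})^2$. The standard inequalities for the singular values of a product give
\[
h_i\le a_1s_i(G_{k-1}),\qquad\prod_{i\le d}h_i\le\prod_{i\le d}a_is_i(G_{k-1}).
\]
Let $V_k=\sum_{i\le d}\log s_i(G_k)$, so that $V_k\ge V_0=0$. By the first inequality, $V_k\le V_{k-1}+d\log(1+a_1)$ for all~$k$. If $s_d(G_k)\ge2$, then $s_i(G_k)\le2h_i$ for $i\le d$, and the second inequality and \eqref{d} give $V_k\le V_{k-1}-16\,d\log(1+a_1)$. Since $V_n\ge0$, this can occur for at most $n/16$ values of~$k$. For any other~$k$, let $P$ be the spectral projection of $G_k$ for the interval $[1,2)$. Then $\dim\ker P<d$ and $PG_kP\le2I$. By \eqref{gram}, $\|PB_k\cdots B_{j+1}\|^2\le2$.
\end{proof}

\subsection{Change of variables for densities of bounded variation}
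The following is a finite-dimensional version of \cite[Proposition~5.6]{Shi15} under a weaker assumption on the density.

\begin{lemma}\label{l:bv}
Let $\rho$ be a probability density of bounded variation on~$\R^n$. There is $C>0$ such that, for any bounded measurable function~$g$ and any map $\Phi:\R^n\to\R^n$ with $\|\Phi\|_{C^1}\le\frac12$,
\[
\Bigl|\int g(\xi+\Phi(\xi))\rho(\xi)\dd\xi-\int g(\xi)\rho(\xi)\dd\xi\Bigr|\le C\|\Phi\|_{C^1}\osc g.
\]
\end{lemma}

\begin{proof}
We may assume that $\|g\|_\infty\le\osc g$. The maps $\Psi_t=\mathrm{id}+t\Phi$, $0\le t\le1$, are diffeomorphisms whose Jacobians are at least $2^{-n}$ and equal $1+O(\|\Phi\|_{C^1})$. After the substitution $\xi\to\Psi_1(\xi)$ in the second integral, it remains to bound $\|\rho\circ\Psi_1-\rho\|_{L^1}$. For smooth~$\rho$, this norm is at most
\[
\|\Phi\|_\infty\int_0^1\bigl\|(\nabla\rho)\circ\Psi_t\bigr\|_{L^1}\dd t\le2^n\|\Phi\|_\infty\|\nabla\rho\|_{L^1}.
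\]
The general case follows by mollification.
\end{proof}

\subsection{Unique continuation from the boundary}
We use the following case of the theorem of Fabre and Lebeau~\cite{FL96}, in the form given by Fabre~\cite{Fab96}. \emph{Let $I$ be an open interval, let $D'\subset\R^2$ be a connected open set, and let the vector field $a$ and the matrix $B$ be smooth and bounded on $I\times D'$. Suppose that $(v,q)\in L^2(I,H^1_{\rm loc})\times L^2_{\rm loc}$ satisfies
\[
\p_tv-\nu\Delta v+\langle a,\nabla\rangle v+Bv+\nabla q=0,\quad\diver v=0.
\]
If $v$ vanishes on $I\times D''$ for a non-empty open set $D''\subset D'$, then $v=0$ on $I\times D'$.}

\begin{proposition}\label{p:uc}
Let $I'\times\Gamma'\subset\Sigma_1$ be an open rectangle. Let $u$, $\psi$, and $\pi$ be smooth on $\overline{I'}\times\overline D$ and satisfy the equations and the boundary condition in~\eqref{adj}. If $\varpi_1=\varpi_2=0$ on $I'\times\Gamma'$, then $\psi=0$ on $I'\times D$.
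\end{proposition}

\begin{proof}
Near $I'\times\Gamma'$ we have $\psi_\tau=O(y^3)$, and $\psi_n=O(y^4)$ by incompressibility. The equation then gives $\nabla\pi=0$ on $I'\times\Gamma'$. Subtracting a function of time, we may assume that $\pi=0$ there. Enlarge $D$ across $\Gamma'$ to a connected open set~$D'$, extend $u$ smoothly, and extend $\psi$ and $\pi$ by zero. The extended functions satisfy the same equations. Since
\[
2(\DD\psi)u=\langle u,\nabla\rangle\psi-\sum_i\psi_i\nabla u_i+\nabla(u\cdot\psi),
\]
the theorem quoted above applies after reversing time.
\end{proof}

\end{document}
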